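\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rank}{rk}
\DeclareMathOperator{\divisor}{div}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Totally real quartic fields with infinite $p$-class field towers\footnote{MSC classes: 11R37 (Primary) 11R29, 11R16, 11G05 (Secondary)}}
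\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every prime $p$, we construct infinitely many real biquadratic fields whose Hilbert $p$-class field tower is infinite. We deduce that, for a positive proportion of real quadratic fields, the Hilbert class field has an infinite $p$-class field tower.
\end{abstract}


\section{Introduction}

Let $K$ be a number field and let $p$ be a prime. We write $\Cl(K)$ for the class group of $K$, and $\rank_p\Cl(K)$ for the dimension of $\Cl(K)[p]$ over $\F_p$. The \emph{$p$-class field tower} of $K$, or $p$-tower for short, is the largest pro-$p$ extension of $K$ unramified at all places, finite or not. If it is infinite, then so is the $p$-tower of every finite extension of $K$.

The theorem of Golod and Shafarevich \cite{GS}, in the form given in \cite{Roquette}, says that the $p$-tower of a field of signature $(r_1,r_2)$ is infinite as soon as
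\begin{equation}
\label{eq:GS}
\rank_p\Cl(K)\geq 2+2\sqrt{r_1+r_2+1}.
\end{equation}
Genus theory provides such fields when $p$ divides the degree \cite{Brumer}. We are concerned with what happens when the degree is not allowed to grow with $p$.

\begin{question}
\label{question}
For which $d$ does there exist, for every prime $p$, a totally real field of degree $d$ with infinite $p$-tower?
\end{question}

One expects $d=2$ to be possible. Indeed, by work of Koch and Venkov \cite{KV} and Schoof \cite{Schoof}, a quadratic field with $\rank_p\Cl(K)\geq 3$ has infinite $p$-tower when $p$ is odd, and the Cohen--Lenstra heuristics predict that such real fields exist for all $p$. Infinite families of them were found by Craig \cite{Craig} for $p=3$ and by Mestre \cite{Mestre92} for $p=5$.

Real places are what makes the question difficult. Nakano \cite{Nakano} constructed fields of any signature with $\rank_p\Cl(K)\geq r_2+1$. This implies \eqref{eq:GS} for totally complex fields of degree at least $14$, but yields a single class of order $p$ in the totally real case. J.~and P.~Gillibert \cite{GG} obtained totally real fields of $p$-rank at least $3$ in degree $4$, and at least $5$ in degree $6$ (for $p\geq 5$), which is still below \eqref{eq:GS}. We know of no published result that provides an admissible value of $d$.

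We settle the case $d=4$, and therefore that of every multiple of $4$.

\begin{theorem}
\label{thm:main}
Let $\Sigma$ be a finite set of primes. There are infinitely many number fields $M$ with the following properties:
\begin{enumerate}
\item[(1)] $M$ is totally real, and Galois over $\Q$ with group $(\Z/2\Z)^2$;
\item[(2)] for every $p\in\Sigma$, the $p$-tower of $M$ is infinite.
\end{enumerate}
\end{theorem}

Our method does not reach $d=2$ or $d=3$. It does show that many real quadratic fields acquire an infinite $p$-tower after one step of their full class field tower.

\begin{corollary}
\label{cor:density}
Let $\Sigma$ be a finite set of primes. For a positive proportion of real quadratic fields $K$, ordered by discriminant, the Hilbert class field of $K$ has infinite $p$-tower for every $p\in\Sigma$.
\end{corollary}

Table~\ref{table1} compares Theorem~\ref{thm:main} with the results mentioned above.

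\begin{table}[ht]
\centering
\caption{Infinite families of totally real fields of degree $d$ with infinite $p$-tower.}
\label{table1}
\medskip
\begin{tabular}{|c|c|l|}
\hline
$p$ & $d$ & reference \\
\hline
any & $p$ & Golod--Shafarevich 1964 \cite{GS}, Brumer 1965 \cite{Brumer} \\
\hline
$3$ & $2$ & Craig 1977 \cite{Craig}, Schoof 1986 \cite{Schoof} \\
\hline
$5$ & $2$ & Schoof 1986 \cite{Schoof}, Mestre 1992 \cite{Mestre92} \\
\hline
any & $4$ & Theorem~\ref{thm:main} \\
\hline
\end{tabular}
\end{table}

The proof has two parts. One is the following criterion. It combines the weighted form of the Golod--Shafarevich inequality \cite[Chap.~7]{Koch} with the use of a Galois action to raise the depth of relations. The latter idea is due to Koch and Venkov, and was developed in \cite{Schoof} and, for CM fields, in \cite{KL}.

\begin{theorem}
\label{thm:criterion}
Let $p$ be an odd prime, and let $K_1$ and $K_2$ be distinct real quadratic fields such that
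$$
\rank_p\Cl(K_1)+\rank_p\Cl(K_2)\geq 4.
$$
Then the $p$-tower of $K_1K_2$ is infinite.
\end{theorem}

\begin{example}
The fields $\Q(\sqrt{32009})$ and $\Q(\sqrt{42817})$ are well-known examples of $3$-rank two. Their compositum therefore has infinite $3$-tower.
\end{example}

To apply the criterion we need real quadratic fields of $p$-rank at least two. The published families cover $p=3,5,7$ \cite{Craig,Mestre83}, while for general $p$ the theorem of Yamamoto \cite{Yamamoto} guarantees only rank one; see the survey \cite{GL20}. The other part of the proof, in \S\S\ref{sec:geometry}--\ref{sec:specialization}, supplies such fields for every odd $p$. It follows the specialization method of Gillibert and Levin \cite{GL12}. The ideal classes come from the class group pairing on an elliptic curve \cite{MT,BC}, applied to points of the kind constructed by Rubin and Silverberg \cite{RS}.


\section{Three points on a twist of $Y^2=X^3-X$}
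\label{sec:geometry}

In this section and the next, $n\geq 3$ is a fixed odd integer, and $e$ runs through the roots $-1,0,1$ of $f(X):=X^3-X$. Let $E_0$ be the elliptic curve $Y^2=f(X)$, and let $\Lambda\in\Q(X)$ be the rational function of degree $n^2$ which gives the action of multiplication by $n$ on abscissae. As $n$ is odd, $\Lambda$ fixes each of $-1,0,1,\infty$. It is unramified above all other points.

Consider the homographies
$$
h_e(X):=e+\kappa_e(X-e),\qquad\text{where}\quad \kappa_0=3,\quad \kappa_{\pm1}=3/2.
$$
Each $h_e$ fixes $e$ and $\infty$, and sends $\pm 1/3$ to the two other roots of $f$. Explicitly,
\begin{equation}
\label{eq:fh}
f(h_0(X))=3X(9X^2-1),\qquad f(h_{\pm1}(X))=\tfrac38(X\mp1)(9X^2-1).
\end{equation}

Let $t$ be an indeterminate, and put $q:=t^4-6t^2+1$ and $u:=(t^2+1)^2/q$. Then
\begin{equation}
\label{eq:u}
qu=(t^2+1)^2,\qquad q(u-1)=8t^2,\qquad q(u+1)=2(t^2-1)^2.
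\end{equation}
Hence the elliptic curve $E: qY^2=f(X)$ over $\Q(t)$ has the rational point
$$
P:=\big(u,\ 4t(t^4-1)/q^2\big).
$$
This point has infinite order, because $u$ is not constant. We set
$$
x:=X(nP)=\Lambda(u),\qquad D:=3(9x^2-1)\in\Q(t).
$$

\begin{lemma}
\label{lem:points}
With the notation above:
\begin{enumerate}
\item[(1)] for each $e$ there is $r_e\in\Q(t)^\times$ such that $Q_e:=(h_e(x),\,r_e\sqrt D)$ lies on $E$;
\item[(2)] $D(0)=24$, and $D(s)\geq 24$ for every real number $s$ which is not a pole of $D$;
\item[(3)] $D$ has a zero in $\Qb$, and all its zeroes are simple. In particular, $D$ is not a square in $\Qb(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $(X,Y)\mapsto q(X-e)$ extends to a homomorphism from $E(\Q(t))$ to $\Q(t)^\times$ modulo squares \cite[Prop.~X.1.4]{Silverman}. It takes the same value at $P$ and at $nP$. By \eqref{eq:u}, the three elements $qx$, $2q(x-1)$ and $2q(x+1)$ are therefore squares in $\Q(t)$. It now follows from \eqref{eq:fh} that $f(h_e(x))/qD$ is a nonzero square for each $e$.

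(2) We have $x(0)=\Lambda(1)=1$. Moreover $D=27(x^2-1)+24$, and we have just seen that $x^2-1$ is a square in $\Q(t)$.

(3) The map $t\mapsto u$ is the quotient by the group $\{t\mapsto\pm t^{\pm1}\}$, and its branch points are $-1,0,1$. Thus $t\mapsto x$ is a nonconstant map, unramified above $\pm1/3$, and $x(\infty)=1$.
\end{proof}

\begin{remark}
The six points $\infty,0,\pm1,\pm1/3$ form an orbit of the homography $X\mapsto(3X+1)/(3-3X)$, of order $6$. Taking $n=1$ in the formulas above, one finds three points on the twist of $E_0$ by $6(t^{12}-33t^8-33t^4+1)$, which is one of the twists of rank three given in \cite{RS}.
\end{remark}

Let $S\neq O$ be a point on an elliptic curve. We denote by $F_S$ the rational function on this curve determined by
\begin{equation}
\label{eq:F}
\divisor(F_S)=n(S)-n(-S)-(nS)+(-nS),\qquad F_S(O)=1.
\end{equation}
This makes sense, since the divisor has degree zero and sum $O$, and its support does not contain $O$. The function $F_S$ is defined over any field of definition of the curve and of $S$. By uniqueness, it satisfies $F_S(-Z)=F_S(Z)^{-1}$.

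We have $h_e(x)\neq x$ because $x$ is not constant, and $h_e(x)\neq u$ because $\deg\Lambda>1$. So we can define
$$
\alpha_e:=F_P(Q_e)\in\Q(t,\sqrt D)^\times.
$$
The conjugate of $Q_e$ over $\Q(t)$ is $-Q_e$, hence $\alpha_e$ has norm $1$ down to $\Q(t)$.

\begin{lemma}
\label{lem:independence}
Let $p$ be a prime factor of $n$, and let $a_{-1},a_0,a_1$ be integers, not all divisible by $p$. Then $\prod_e\alpha_e^{a_e}$ is not a $p$-th power in $\Qb(t,\sqrt D)$.
\end{lemma}

\begin{proof}
We work in $\Omega:=\Qb(t,\sqrt q,\sqrt D)$, over which we identify $E$ with $E_0$. For $Z\in E_0(\Omega)$, let $\Qb(Z)$ be the field generated over $\Qb$ by the coordinates of $Z$. Put
$$
A:=\Qb(nP),\qquad A':=\Qb(P),\qquad B:=A(Q_{-1},Q_0,Q_1),\qquad B':=BA'.
$$

The four polynomials $f(X)$ and $(X-e)(9X^2-1)$ are independent modulo squares in $\Qb(X)$. By \eqref{eq:fh}, the extension $B/\Qb(x)$ thus has group $(\Z/2\Z)^4$. In particular $[B:\Qb(Q_e)]=8$, and for each $e$ there is $\sigma_e\in\Gal(B/A)$ which sends $Q_e$ to $-Q_e$ and fixes the two other points. The extension $A'/A$ is Galois with group $E_0[n]$, acting by translation on $P$. As $n$ is odd, restriction gives $\Gal(B'/B)\simeq\Gal(A'/A)$. Finally, $\Omega=B'(t)$ has degree dividing $4$ over $B'$, because $\Qb(t)/\Qb(u)$ is Galois of degree $4$.

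Choose $T\in E_0(\Qb)$ of exact order $n$, and let $\tau\in\Gal(B'/B)$ send $P$ to $P+T$. The divisor of $F_{P+T}/(F_PF_T)$ is $n$ times
$$
(P+T)-(-P-T)-(P)+(-P)-(T)+(-T).
$$
The latter divisor is principal, and its support does not contain $O$. Hence $F_{P+T}=F_PF_TH^n$ for some $H\in B'(E_0)$ with $H(O)=1$. The point $Q_e$ is not in this support either: it is nonconstant, different from $\pm P$, and fixed by $\tau$. Evaluating at $Q_e$, we find
\begin{equation}
\label{eq:tau}
\tau(\alpha_e)/\alpha_e\equiv\beta_e \pmod{(B'^\times)^n},\qquad\text{where}\quad\beta_e:=F_T(Q_e)\in\Qb(Q_e).
\end{equation}

Suppose that $\prod\alpha_e^{a_e}$ is a $p$-th power in $\Omega$. Since $[\Omega:B']$ is prime to $p$, it is a $p$-th power in $B'$. By \eqref{eq:tau}, the element $\beta:=\prod\beta_e^{a_e}$ of $B$ is then a $p$-th power in $B'$. Since $\Gal(B'/B)\simeq\Gal(A'/A)$, Kummer theory shows that $\beta\in A^\times(B^\times)^p$. Consequently
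$$
\beta/\sigma_e(\beta)=\beta_e^{2a_e}
$$
is a $p$-th power in $B$ for every $e$. Choose $e$ with $p\nmid a_e$. Then $\beta_e$ is a $p$-th power in $B$, hence in its subfield $\Qb(Q_e)$ of index $8$.

As $Q_e$ is a generic point of $E_0$, this means that $F_T$ is a $p$-th power in $\Qb(E_0)$. But $\divisor(F_T)=n(T)-n(-T)$, so we obtain $(2n/p)T=O$. This contradicts the choice of $T$.
\end{proof}


\section{Specialization to real quadratic fields}
\label{sec:specialization}

For a number field $K$, let $\Sel^p(K)$ be the subgroup of $K^\times/(K^\times)^p$ formed by the classes whose valuation at every finite place is divisible by $p$. Taking the $p$-th root of a principal ideal gives an exact sequence
$$
1\longrightarrow\OO_K^\times/(\OO_K^\times)^p\longrightarrow\Sel^p(K)\longrightarrow\Cl(K)[p]\longrightarrow1.
$$
When $K$ is real quadratic and $p$ is odd, it follows that
\begin{equation}
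\label{eq:Sel}
\rank_p\Cl(K)=\dim\Sel^p(K)-1.
\end{equation}

We now substitute a rational number $s$ for $t$. With finitely many exceptions, the following holds. The curve $E$ specializes to an elliptic curve $E_s$ over $\Q$. The points $P$ and $Q_e$ specialize to points $P_s$ and $Q_{e,s}$ with $2nP_s\neq O$ and $Q_{e,s}\notin\{O,\pm P_s,\pm nP_s\}$. The element $\alpha_e$ specializes to
$$
\alpha_{e,s}=F_{P_s}(Q_{e,s})\in K_s^\times,\qquad\text{where}\quad K_s:=\Q\big(\sqrt{D(s)}\big).
$$
We call such values of $s$ \emph{regular}.

\subsection{Valuations}

The next lemma is where we use the fact that both fixed points of $h_e$ are abscissae of $2$-torsion points.

\begin{lemma}
\label{lem:valuations}
Let $s$ be regular, and let $v$ be a finite place of $K_s$ not dividing $6$. Then $n$ divides $v(\alpha_{e,s})$ for each $e$.
\end{lemma}

\begin{proof}
We fix $e$, and drop the indices $e$ and $s$. Let $w$ be a normalized valuation above $v$ of the field $K':=K(\sqrt{q(s)})$. As $n$ is odd, it suffices to show that $n$ divides $w(\alpha)$. Over $K'$ we identify $E$ with $E_0$, which has good reduction at $w$. For $Z\in E_0(K')\setminus\{O\}$, the integer
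$$
\lambda(Z):=\max\big(0,-\tfrac12w(X(Z))\big)=\lambda(-Z)
$$
is the intersection number of the sections $Z$ and $O$ on the smooth model of $E_0$ at $w$.

On this model, the divisor of $F_P$ is the combination of sections given by \eqref{eq:F}, plus $c$ times the special fiber for some integer $c$. For $Z\neq\pm P,\pm nP$ we thus have
$$
w(F_P(Z))=n\lambda(Z-P)-n\lambda(Z+P)-\lambda(Z-nP)+\lambda(Z+nP)+c.
$$
Taking $Z=O$ gives $c=0$. Taking $Z=Q$, we see that it is enough to prove
\begin{equation}
\label{eq:lambda}
\lambda(Q+nP)=\lambda(Q-nP).
\end{equation}

Translate abscissae by $-e$, which does not affect $\lambda$. The equation of $E_0$ becomes
$$
Y^2=X(X^2+aX+b),\qquad a=3e,\quad b=3e^2-1.
$$
The points $nP$ and $Q$ now have abscissae $\xi:=x(s)-e\neq0$ and $\kappa\xi$. By the addition law, the abscissae $\xi_\pm$ of $Q\pm nP$ satisfy
$$
\xi_++\xi_-=\frac{2(\kappa+1)(\kappa\xi^2+b)+4a\kappa\xi}{(\kappa-1)^2\,\xi},
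\qquad
\xi_+\xi_-=\left(\frac{\kappa\xi^2-b}{(\kappa-1)\,\xi}\right)^2.
$$
The numbers $b$, $\kappa$ and $\kappa-1$ are units at $w$. Put $m:=|w(\xi)|$. If $m=0$, the sum and the product of $\xi_+$ and $\xi_-$ are integral, so both sides of \eqref{eq:lambda} vanish. If $m>0$, then
$$
w(\xi_++\xi_-)\geq-m\qquad\text{and}\qquad w(\xi_+\xi_-)=-2m.
$$
This forces $w(\xi_+)=w(\xi_-)=-m$, and \eqref{eq:lambda} holds again.
\end{proof}

\subsection{Choice of the parameter}

We use Hilbert's irreducibility theorem with weak approximation: given a thin subset of $\Q$ and a finite set $\mathcal S$ of primes, the complement of this subset is dense in $\prod_{\ell\in\mathcal S}\Q_\ell$ (see \cite[\S\S3.4--3.5]{Serre}).

\begin{proposition}
\label{prop:quadratic}
For every integer $N$, there exists a real quadratic field $K$ such that:
\begin{enumerate}
\item[(1)] $\rank_p\Cl(K)\geq2$ for every prime $p$ dividing $n$;
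\item[(2)] $K\otimes\Q_2\simeq\Q_2(\sqrt6)$;
\item[(3)] at least $N$ primes ramify in $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:points}(3), the numerator of $D$ is a nonconstant separable polynomial. So for infinitely many primes $\ell$ it has a simple root modulo $\ell$ which is not a root of the denominator. For such $\ell$, the set of $s\in\Z_\ell$ with $v_\ell(D(s))=1$ is open and nonempty. Fix $N$ such primes $\ell_1,\dots,\ell_N$, all greater than $3$, and consider the conditions
\begin{enumerate}
\item[(C1)] $D(s)\in6\,(\Q_\ell^\times)^2$ for $\ell=2$ and $\ell=3$;
\item[(C2)] $v_{\ell_i}(D(s))=1$ for $i=1,\dots,N$.
\end{enumerate}
Since $D(0)=24$, condition (C1) holds when $s$ is close enough to $0$ in $\Q_2$ and in $\Q_3$.

Let $p$ be a prime dividing $n$, and let $(a_e)\in\{0,\dots,p-1\}^3$ be nonzero. By Lemmas~\ref{lem:points}(3) and~\ref{lem:independence}, the algebra obtained from $\Q(t)$ by adjoining $\sqrt D$ and a $p$-th root of $\prod\alpha_e^{a_e}$ is a field of degree $2p$. For $s$ outside a thin set, these finitely many algebras all specialize to fields. For such $s$, the field $K_s$ is quadratic, and the three elements $\alpha_{e,s}$ are linearly independent in $K_s^\times/(K_s^\times)^p$ for every $p\mid n$.

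Choose a regular $s$ outside this thin set which satisfies (C1) and (C2), and let $K:=K_s$. This field is real by Lemma~\ref{lem:points}(2), and it has properties (2) and (3). By (C1), a place $v$ of $K$ above $2$ or $3$ is invariant under conjugation. As $\alpha_{e,s}$ has norm $1$, it follows that $v(\alpha_{e,s})=0$. Together with Lemma~\ref{lem:valuations}, this shows that the $\alpha_{e,s}$ span a subspace of dimension $3$ of $\Sel^p(K)$. Property (1) follows from \eqref{eq:Sel}.
\end{proof}


\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:criterion}}

Let $p$ be an odd prime. Let $M$ be a real biquadratic field, with Galois group $\Delta$ and quadratic subfields $K_1,K_2,K_3$. Let $\chi_i$ be the character of $\Delta$ attached to $K_i$, and put $d_i:=\rank_p\Cl(K_i)$. Every $\Z_p[\Delta]$-module is the direct sum of its eigenspaces for the characters $1,\chi_1,\chi_2,\chi_3$.

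In \S\S\ref{sec:relations}--\ref{sec:weights} we suppose that the $p$-tower $L$ of $M$ is finite, and we put $G:=\Gal(L/M)$. The field $L$ is Galois over $\Q$. By the Schur--Zassenhaus theorem we may lift $\Delta$ to a subgroup of $\Gal(L/\Q)$, which then acts on $G$ by conjugation.

\subsection{Generators and relations}
\label{sec:relations}

The following is Shafarevich's bound for the number of relations, with the action of $\Delta$ taken into account (compare \cite{Roquette,Schoof}).

\begin{lemma}
\label{lem:homology}
The trivial character occurs neither in $H_1(G,\F_p)$ nor in $H_2(G,\F_p)$. The multiplicity of $\chi_i$ is equal to $d_i$ in $H_1(G,\F_p)$, and is at most $d_i+1$ in $H_2(G,\F_p)$.
\end{lemma}

\begin{proof}
The Artin map identifies the $\Delta$-module $H_1(G,\Z)$ with $\Cl(M)\otimes\Z_p$. Its invariant part is zero, and its $\chi_i$-eigenspace is $\Cl(K_i)\otimes\Z_p$. This proves the statements on $H_1$.

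Let $C_L$ be the id\`ele class group of $L$, and let $U_L$ be the group of id\`eles which are units at all finite places. There is an exact sequence of $\Gal(L/\Q)$-modules
$$
1\longrightarrow\OO_L^\times\longrightarrow U_L\longrightarrow C_L\longrightarrow\Cl(L)\longrightarrow1.
$$
The $G$-module $U_L$ is cohomologically trivial because $L/M$ is unramified. So is $\Cl(L)$, whose order is prime to $p$ by maximality of $L$. Hence
$$
H_2(G,\Z)=\widehat H^{-3}(G,\Z)\simeq\widehat H^{-1}(G,C_L)\simeq\widehat H^0(G,\OO_L^\times)=\OO_M^\times/N_{L/M}\OO_L^\times.
$$
The first isomorphism is the cup product with the fundamental class of $L/M$ \cite[\S11]{Tate}. This class is the restriction of the fundamental class of $L/\Q$, so all these isomorphisms commute with $\Delta$.

Thus $H_2(G,\Z)\otimes\F_p$ is a quotient of $\OO_M^\times\otimes\F_p\simeq\chi_1\oplus\chi_2\oplus\chi_3$. We conclude by the universal coefficient sequence
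\[
0\longrightarrow H_2(G,\Z)\otimes\F_p\longrightarrow H_2(G,\F_p)\longrightarrow H_1(G,\Z)[p]\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{A weighted inequality}
\label{sec:weights}

Our construction gives no information on $d_3$. We eliminate it by giving weight two to the generators of type $\chi_3$.

\begin{lemma}
\label{lem:inequality}
Put $m:=d_1+d_2$. Then for every real number $z$ with $0<z<1$ we have
$$
1-mz+z^2+(m+2)z^3>0.
$$
\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal of $\F_p[G]$. It is nilpotent, and $I/I^2\simeq H_1(G,\F_p)$. Choose eigenvectors for $\Delta$ in $I$ which lift a basis of $I/I^2$. They define a $\Delta$-equivariant surjection
$$
R:=\F_p\langle U_1,\dots,U_g\rangle\longrightarrow\F_p[G]
$$
from a free associative algebra, where $\Delta$ acts on each variable through one of $\chi_1,\chi_2,\chi_3$. Let $J$ be its kernel, and let $\mm$ be the ideal generated by the variables, so that $J\subset\mm^2$.

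The left $\F_p[G]$-module $\mm/J\mm$ is free on the $U_i$. The exact sequence
$$
0\longrightarrow J/J\mm\longrightarrow\mm/J\mm\longrightarrow\F_p[G]\longrightarrow\F_p\longrightarrow0
$$
therefore yields an isomorphism of $\Delta$-modules
$$
H_2(G,\F_p)=\Tor_2^{\F_p[G]}(\F_p,\F_p)\simeq J/(\mm J+J\mm).
$$
Choose eigenvectors $\rho_j\in J$ which lift a basis of this space. Nakayama's lemma, applied to $J/J\mm$, gives
\begin{equation}
\label{eq:J}
J=\sum_jR\rho_j+J\mm.
\end{equation}

Give $U_i$ the weight $w_i=1$ if its character is $\chi_1$ or $\chi_2$, and the weight $w_i=2$ if its character is $\chi_3$. The nontrivial element of $\Gal(M/K_3)$ acts on a monomial of weight $w$ by $(-1)^w$. Every monomial in $\rho_j$ has length at least two, hence weight at least two. If $\rho_j$ has character $\chi_1$ or $\chi_2$, this weight is moreover odd. So all monomials in $\rho_j$ have weight at least $w'_j$, where
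$$
w'_j:=\begin{cases}3&\text{if $\rho_j$ has character $\chi_1$ or $\chi_2$,}\\ 2&\text{if $\rho_j$ has character $\chi_3$.}\end{cases}
$$

For $k\in\Z$, let $R_k$ be the span of the monomials of weight greater than $k$, and put $c_k:=\dim R/(R_k+J)$. We have $c_k=0$ for $k<0$, and $1\leq c_k\leq\#G$ for $k\geq0$. For $k\geq0$, consider the surjection
$$
\mm/(R_k+J\mm)\longrightarrow\mm/(R_k+J).
$$
Its target has dimension $c_k-1$. Its source has dimension $\sum_ic_{k-w_i}$, because $\mm=\bigoplus RU_i$ and $R_k+J\mm=\bigoplus(R_{k-w_i}+J)U_i$. By \eqref{eq:J}, its kernel is the sum of the images of the $R\rho_j$. The image of $R\rho_j$ has dimension at most $c_{k-w'_j}$, since $(R_{k-w'_j}+J)\rho_j\subset R_k+J\mm$. Therefore
$$
c_k-\sum_ic_{k-w_i}+\sum_jc_{k-w'_j}\geq1\qquad\text{for all }k\geq0.
$$
Multiplying by $z^k$ and summing over $k$, we obtain
$$
\Big(\sum_{k\geq0}c_kz^k\Big)\Big(1-\sum_iz^{w_i}+\sum_jz^{w'_j}\Big)\geq\frac1{1-z}.
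$$
The second factor is thus positive. By Lemma~\ref{lem:homology}, it is at most
\[
1-mz-d_3z^2+(d_3+1)z^2+(m+2)z^3=1-mz+z^2+(m+2)z^3.\qedhere
\]
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
At $z=2/5$, the polynomial in Lemma~\ref{lem:inequality} takes the value $(161-42m)/125$. This is negative for $m\geq4$, so the $p$-tower of $K_1K_2$ cannot be finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an odd integer $n\geq3$ divisible by all odd primes in $\Sigma$. Letting $N$ grow in Proposition~\ref{prop:quadratic}, we obtain infinitely many real quadratic fields which satisfy (1) and (2) of that proposition and in which at least $8$ primes ramify. Let $M=K_1K_2$ be the compositum of two of them. There are infinitely many such $M$.

For odd $p\in\Sigma$, the $p$-tower of $M$ is infinite by Theorem~\ref{thm:criterion}. For $p=2$, genus theory gives $\rank_2\Cl(K_1)\geq6>2+2\sqrt3$. By \eqref{eq:GS} the $2$-tower of $K_1$ is infinite, hence so is that of $M$.
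\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
Fix one of the fields $M$ just constructed. Its completions above $2$ are isomorphic to $\Q_2(\sqrt6)$. Let $\delta$ be a positive squarefree integer which is congruent to $6$ modulo $16$ and divisible by all odd primes ramified in $M$. These integers have positive density, and the field $K:=\Q(\sqrt\delta)$ has discriminant $4\delta$.

The extension $KM/K$ is abelian, and we check that it is unramified. The infinite places split, because $KM$ is totally real. The place above $2$ splits, because $\Q_2(\sqrt\delta)=\Q_2(\sqrt6)$. An odd prime which ramifies in $M$ has ramification index $2$ in both $M$ and $K$, so $KM/K$ is unramified above it by Abhyankar's lemma.

The Hilbert class field of $K$ therefore contains $M$, and has infinite $p$-tower for every $p\in\Sigma$.
\end{proof}


\end{document}
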